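\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal nonconvex minimization by gradient descent without momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that step sizes alone suffice to accelerate nonconvex optimization. For functions with a Lipschitz continuous gradient and Hessian, we give a step-size rule with which plain gradient descent finds a point of gradient norm at most $\eps$ in $O(\eps^{-7/4})$ iterations. No first-order method has a better bound, and all earlier methods that attain it move along combinations of several gradients. Our rule follows a fixed sequence of short and long steps and returns to its beginning when a weighted sum of squared gradient norms becomes large. It uses no function values, trial points, or target accuracy. We also prove that some feedback is necessary: every predetermined sequence of step sizes needs $\Omega(\eps^{-2})$ iterations. The main difficulty is that long steps amplify the errors caused by a changing Hessian. We overcome it with a multilevel stability estimate.
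\end{abstract}

\section{Introduction}
We consider the unconstrained problem
\[
\min_{x\in\R^d}\ f(x),
\]
where $f$ is bounded below, possibly nonconvex, and smooth in the following sense.

\begin{assumption}\label{asm}
There are constants $L,M>0$ such that, for all $x,y\in\R^d$,
\begin{itemize}
\item[(a)] $\|\nabla f(x)-\nabla f(y)\|\le L\|x-y\|$,
\item[(b)] $\|\nabla^2 f(x)-\nabla^2 f(y)\|\le M\|x-y\|$.
\end{itemize}
\end{assumption}

A point $x$ is $\eps$-stationary if $\|\nabla f(x)\|\le\eps$. The most basic way to find one is gradient descent (GD),
\begin{equation}\label{eq:gd}
x_{k+1}=x_k-\eta_k\nabla f(x_k),
\end{equation}
which takes $O(\eps^{-2})$ iterations with $\eta_k=1/L$. The best complexity that first-order methods can achieve under Assumption~\ref{asm} is $\Theta(\eps^{-7/4})$; see \cite{LL,MT} for the upper bound and \cite{Zhou,ZWZ} for the lower bound.

The known methods that beat $\eps^{-2}$ all leave the form \eqref{eq:gd}, and the faster rate is commonly credited to momentum \cite{JNJ}. In convex optimization, however, GD can be accelerated just by choosing $\eta_k$ well \cite{Young,Grimmer,AP}. To our knowledge, it has been open whether any step-size rule improves on $\eps^{-2}$ for nonconvex functions. Steps of size $O(1/L)$ cannot do so, as a function with a long linear piece of slope $2\eps$ shows. One therefore needs steps far beyond the range $\eta_k<2/L$ in which descent is guaranteed, and there is no convexity to control them.

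This paper settles the question with the following results.
\begin{itemize}
\item GD with a suitable step-size rule finds an $\eps$-stationary iterate in $O(\eps^{-7/4})$ iterations. The bound has no logarithmic factor and is optimal in $\eps$, $L$, $M$, and the initial gap (Theorem~\ref{thm:main}).
\item The rule observes only gradient norms. It never rejects a step and does not take $\eps$ as input. With function values, a variant also dispenses with knowledge of $L$ and $M$ (Corollary~\ref{cor:free}).
\item Feedback cannot be avoided. Any sequence of step sizes fixed in advance needs $\Omega(\eps^{-2})$ iterations, even for $d=1$ (Theorem~\ref{thm:lower}).
\item With small random perturbations, the method finds second-order stationary points in $\tilde O(\eps^{-7/4})$ iterations (Theorem~\ref{thm:second}). Up to logarithms, GD thus escapes saddle points as fast as accelerated GD does in \cite{JNJ}.
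\end{itemize}

Our restart test and descent condition follow the analysis of restarted accelerated GD by Marumo and Takeda \cite{MT}. Their Jensen-type inequality says that the gradient is affine on a set of points, up to an error quadratic in the spread of those points. Their restart test keeps the spread small and turns a large spread into a decrease of $f$. We adapt this test to long steps. The inequality shows that a short step followed by a long one acts as a single step, with an error governed by the short step alone. The main challenge is to prove a similar bound over many scales, in the presence of negative curvature, while losing only a constant factor.

\paragraph{Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\Delta:=f(x_{\rm init})-\inf f$ for the gap at the initial point. For a finite sequence $\cI$ of step sizes, $T(\cI):=\sum_{\eta\in\cI}\eta$ is its \emph{duration}, and $P_\cI(\lambda):=\prod_{\eta\in\cI}(1-\eta\lambda)$. The notation $\tilde O$ omits logarithmic factors.

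\section{Related work}
We review the two lines of research that meet in this paper.

\subsection{Methods with complexity better than $\eps^{-2}$}
Table~\ref{tab} lists representative results. Bounds of $\tilde O(\eps^{-7/4})$ were obtained with Hessian-vector products \cite{AABHM,CDHS18} and with momentum combined with negative curvature steps \cite{CDHS17,JNJ}. Li and Lin \cite{LL} removed the logarithm by restarting a momentum method, and Marumo and Takeda \cite{MT} made this approach parameter-free. More recent methods keep the momentum and drop the restart \cite{Hermant,US}. We do the opposite. Other routes use online learning \cite{CMO} or, in moderate dimension, quasi-Newton matrices \cite{JMP}.

Zhou \cite{Zhou} proved the matching lower bound. If $\eps$ is at most a small universal constant times $\min\{L^2/M,(L\Delta)^{1/2},M^{1/3}\Delta^{2/3}\}$, then every deterministic first-order method needs
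\begin{equation}\label{eq:zhou}
\Omega\bigl(\Delta L^{1/2}M^{1/4}\eps^{-7/4}\bigr)
\end{equation}
queries on some function of sufficiently high dimension. Randomized methods are treated in \cite{ZWZ}.

\begin{table}[t]
\centering
\caption{Dimension-free complexity bounds under Assumption~\ref{asm}.}\label{tab}
\smallskip
\begin{tabular}{@{}llcl@{}}\toprule
Reference & Source of acceleration & Form \eqref{eq:gd} & Complexity\\\midrule
GD with $\eta_k=1/L$ & none & \checkmark & $O(\eps^{-2})$\\
\cite{AABHM,CDHS18} & Hessian-vector products & & $\tilde O(\eps^{-7/4})$\\
\cite{CDHS17,JNJ} & momentum, negative curvature & & $\tilde O(\eps^{-7/4})$\\
\cite{LL,MT} & momentum, restart & & $O(\eps^{-7/4})$\\
\cite{Hermant} & randomized momentum & & $O(\eps^{-7/4})$\\
\textbf{This work} & step sizes, restart & \checkmark & $O(\eps^{-7/4})$\\\bottomrule
\end{tabular}
\end{table}

\subsection{Acceleration by step sizes}
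On convex quadratics, reciprocals of Chebyshev nodes are optimal step sizes \cite{Young}. Their order matters for stability, and Lebedev and Finogenov \cite{LF} gave a stable recursive order. Agarwal, Goel, and Zhang \cite{AGZ} bounded the effect of additive noise for this ``fractal'' order and also studied its reversal, which keeps the iterates on a quadratic from growing. Our blocks of steps are of this reversed type, and we claim no novelty for them. What is new is their stability under a varying and indefinite Hessian.

Beyond quadratics, long steps help for smooth convex functions \cite{Grimmer}. The silver schedule \cite{AP} gives an objective gap of $O(k^{-\log_2(1+\sqrt2)})\approx O(k^{-1.27})$, short of the $O(k^{-2})$ given by momentum. Random step sizes give full acceleration for separable strongly convex functions \cite{AP2}. These analyses rely on convexity. For nonconvex functions, Cartis, Gould, and Toint \cite{CGT} built one-dimensional examples on which GD with standard step sizes needs nearly $\eps^{-2}$ iterations. Theorem~\ref{thm:lower} is in the same spirit but allows arbitrarily long steps.

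\section{Hessian-free inequalities and pairs of steps}\label{sec:pair}
We use two inequalities from \cite[Section~3]{MT}, the first in its two-point form.

\begin{lemma}[\cite{MT}]\label{lem:mt}
Under Assumption~\ref{asm}(b), the following hold for all $x,y\in\R^d$ and $a\in[0,1]$:
\begin{align}
\|\nabla f(ax+(1-a)y)-a\nabla f(x)-(1-a)\nabla f(y)\|&\le\tfrac M2a(1-a)\|x-y\|^2,\label{eq:jensen}\\
f(x)-f(y)&\le\tfrac12\ip{\nabla f(x)+\nabla f(y)}{x-y}+\tfrac M{12}\|x-y\|^3.\label{eq:trap}
\end{align}
\end{lemma}

Put $\Lambda:=2L$. The Jensen-type inequality \eqref{eq:jensen} has a consequence that illustrates our choice of step sizes.

\begin{lemma}[Two steps act as one]\label{lem:pair}
Let $0<\eta'\le\eta''$ satisfy $1/\eta'+1/\eta''=\Lambda$. Let $x_1=x-\eta'\nabla f(x)$, $x_2=x_1-\eta''\nabla f(x_1)$, and $\bar x=x-\nabla f(x)/\Lambda$. Under Assumption~\ref{asm}(b),
\[
\bigl\|x_2-x+(\eta'+\eta'')\nabla f(\bar x)\bigr\|\le\frac{2M}{\Lambda^3}\|\nabla f(x)\|^2.
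\]
\end{lemma}
\begin{proof}
For $a=\eta'/(\eta'+\eta'')$ we have $\bar x=ax+(1-a)x_1$ and $(\eta'+\eta'')a(1-a)=1/\Lambda$. Apply \eqref{eq:jensen} to $x$ and $x_1$, multiply by $\eta'+\eta''$, and use $\eta'\le2/\Lambda$.
\end{proof}

The error bound does not depend on $\eta''$, however large it is. For a convex quadratic with Hessian $H\preceq\Lambda I$, the map $x\mapsto\nabla f(\bar x)$ is the gradient of a quadratic with Hessian $H(I-H/\Lambda)\preceq(\Lambda/4)I$. Two steps therefore simulate one step on a problem with a quarter of the curvature. Repeating this $j$ times suggests that $2^j$ steps can safely have duration $4^j/\Lambda$. Lemma~\ref{lem:block} below is the multilevel counterpart of Lemma~\ref{lem:pair}.

\section{Algorithm}
The method is given in Algorithm~\ref{alg}. It uses the constants
\[
c:=10^{-5},\qquad \tau_j:=\frac{4^j}{\Lambda},\qquad b_j:=\frac{c^2}{M^2\tau_j^3}\qquad(j\ge0).
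\]
An \emph{epoch} is the period between two resets of $S$, and \emph{stage} $j$ of an epoch is the $j$th pass of the outer loop.

\begin{algorithm}[t]
\caption{Gradient descent with restarted long steps}\label{alg}
\begin{algorithmic}[1]
\Require $x_{\rm init}\in\R^d$; $L,M>0$
\State $x\gets x_{\rm init}$
\State $S\gets0$\label{l:reset}
\For{$j=0,1,2,\dots$}
  \For{each $\bar\eta$ in the block $B(j,1)$, in order}\label{l:block}
    \State $g\gets\nabla f(x)$; stop if $g=0$
    \State $\eta\gets\min\{\bar\eta,\ \max\{b_j-S,0\}/\|g\|^2\}$\label{l:clip}
    \State $x\gets x-\eta g$, \ $S\gets S+\eta\|g\|^2$
    \If{$S\ge b_j$} \textbf{go to} Line~\ref{l:reset}\label{l:test}\EndIf
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Blocks of step sizes (Line~\ref{l:block})}
For $0<\alpha\le1$, the \emph{block} $B(j,\alpha)$ of level $j$ is a sequence of $2^j$ step sizes. The block $B(0,\alpha)$ is the single step $1/(\alpha\Lambda)$. For $j\ge0$,
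\[
B(j+1,\alpha):=B(j,1-a)\text{ followed by }B(j,a),\qquad a:=\tfrac12\bigl(1-\sqrt{1-\alpha}\bigr).
\]
We call the two halves of a block $B$ its \emph{head} $B'$ and its \emph{tail} $B''$, and we set $T(B''):=0$ at level $0$. A block is \emph{tame} if $\alpha\ge1/2$. In units of $1/\Lambda$, stages $0$, $1$, and $2$ are approximately $(1)$, $(2,2)$, and $(1.17,6.83,1.17,6.83)$.

Define polynomials by $\ell_0(\lambda):=\lambda/\Lambda$ and $\ell_{j+1}:=4\ell_j(1-\ell_j)$. Each of them maps $[0,\Lambda]$ into $[0,1]$.

\begin{lemma}\label{lem:alg}
Let $B=B(j,\alpha)$ and $\lambda\in[0,\Lambda]$.
\begin{itemize}
\item[(a)] $T(B)=\tau_j/\alpha$ and $P_B=1-\ell_j/\alpha$.
\item[(b)] $\|P_B(X)-P_B(Y)\|\le T(B)\|X-Y\|$ for symmetric $X,Y$ with spectra in $[0,\Lambda]$. In particular, $|1-P_B(\lambda)|\le T(B)\lambda$.
\item[(c)] If $j\ge1$, then $B'$ is tame and $|P_{B''}(\lambda)|\le T(B'')/T(B')$.
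\item[(d)] If $B$ is tame, then $|P_B(\lambda)|\le1$ and $T(B'')\le\frac67T(B)$.
\item[(e)] Every proper prefix of $B$ is a concatenation of tame blocks.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows by induction from $4a(1-a)=\alpha$, which gives
\[
\frac1{1-a}+\frac1a=\frac4\alpha,\qquad\Bigl(1-\frac\ell{1-a}\Bigr)\Bigl(1-\frac\ell a\Bigr)=1-\frac{4\ell(1-\ell)}\alpha.
\]
Hence $T(B')=aT(B)$ and $T(B'')=(1-a)T(B)$.

For (b), write $4X(I-X)=I-(I-2X)^2$. This map is $4$-Lipschitz on $\{0\preceq X\preceq I\}$, because $\|I-2X\|\le1$ there. Thus $\ell_j$ is $\tau_j$-Lipschitz on symmetric matrices with spectra in $[0,\Lambda]$.

For (c), use $a\le1/2$ and $|1-\ell/a|\le(1-a)/a$ for $\ell\in[0,1]$. For (d), note that $\alpha\ge1/2$ implies $a\ge1/7$. Finally, a proper prefix of $B$ is either a proper prefix of $B'$, or $B'$ followed by a proper prefix of $B''$. Induction gives (e).
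\end{proof}

Stage $j$ has duration $\tau_j$. The stages before it have the polynomial $Q_j:=\prod_{i<j}(1-\ell_i)$. Since $\ell_j(\lambda)=\tau_j\lambda Q_j(\lambda)$, we have, for $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:Q}
0\le Q_j(\lambda)\le\min\Bigl\{1,\frac1{\tau_j\lambda}\Bigr\},\qquad\sum_{j\ge0}\tau_jQ_j(\lambda)^2\le\frac8{3\lambda}.
\end{equation}
The second bound follows by summing two geometric series, split at $\tau_j=1/\lambda$.

Number the steps of an epoch as $\eta_0,\eta_1,\dots$, and let $p_i(\lambda):=\prod_{l<i}(1-\eta_l\lambda)$. If step $i$ belongs to stage $j$, then Lemma~\ref{lem:alg}(d) and (e) give
\begin{equation}\label{eq:p}
|p_i|\le Q_j\quad\text{and}\quad|p_{i+1}|\le Q_j\qquad\text{on }[0,\Lambda].
\end{equation}
This remains true if step $i$ is shortened, since $p_{i+1}$ is then a convex combination of $p_i$ and its unshortened version.

\paragraph{Restart mechanism (Lines~\ref{l:clip} and~\ref{l:test})}
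The scalar $S=\sum_i\eta_i\|\nabla f(x_i)\|^2$ measures the movement within the epoch, and $b_j$ is its budget. As in \cite{MT}, the budget shrinks as the epoch grows longer and does not involve $\eps$. Line~\ref{l:clip} shortens a step that would exceed the budget, and such a step ends the epoch. If the budget of a new stage is already spent, the step is zero and can be skipped. A restart resets the step sizes only; it does not move $x$.

\section{Complexity analysis}
The analysis rests on the following descent condition, which is the counterpart for GD of the one in \cite{MT}.

\begin{proposition}\label{prop:descent}
Under Assumption~\ref{asm}, the first $k$ steps $x_0,\dots,x_k$ of any epoch satisfy
\begin{equation}\label{eq:descent}
f(x_k)\le f(x_0)-\frac1{30}\sum_{i<k}\eta_i\|\nabla f(x_i)\|^2.
\end{equation}
\end{proposition}

This is the inequality that short steps satisfy, although the steps here can be arbitrarily long. We first outline the proof. The gradients obey a linear recursion $g_{i+1}=(I-\eta_iH_i)g_i$, where $H_i$ is an averaged Hessian. The budget bounds the total variation of the matrices $H_i$. For positive semidefinite matrices, we show that the blocks are stable under such variation. We then treat negative curvature as an external force, whose effect is paid for by the extra decrease that it produces.

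Sections~\ref{sec:stab} and~\ref{sec:neg} use only linear algebra, in the following setting.

\begin{condition}\label{cond}
Let $J\ge1$, $\tau:=\tau_J$, and $\gamma:=2c/\tau$. The steps $\eta_0,\dots,\eta_{k-1}$ are the first $k$ entries of $B(0,1),B(1,1),\dots$. The last one belongs to stage $J$ and may be shortened. The symmetric matrices $H,H_0,\dots,H_{k-1}$ satisfy
\[
\|H\|\le L,\qquad\|H_i-H\|\le\gamma,\qquad\sum_{i<k-1}\|H_{i+1}-H_i\|\le\gamma.
\]
\end{condition}

The total duration $t:=\sum_{i<k}\eta_i$ is at most $4\tau/3$. Every step is at most $\tau/2$, because both halves of stage $J$ have duration $\tau/2$. Let $N$ be the positive semidefinite part of $\gamma I-H$, and put
\[
A:=H+N,\qquad A_i:=H_i+N.
\]
Since $\gamma\le L$, the spectrum of $A$ lies in $[\gamma,L]$, and that of each $A_i$ lies in $[0,\Lambda]$. For an interval $\cI$ of steps, let $\Phi_\cI$ be the product of the matrices $I-\eta_iA_i$ over $\cI$, with later steps on the left.

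\subsection{Stability of the blocks}\label{sec:stab}
For a block $B$ among the $k$ steps, let $A_B$ be the matrix $A_i$ of its first step. Let $V(B)\le\gamma$ be the sum of $\|A_{i+1}-A_i\|$ over consecutive steps inside $B$.

\begin{lemma}\label{lem:block}
Suppose that Condition~\ref{cond} holds and no step is shortened. Every block $B$ among the $k$ steps satisfies
\[
\|\Phi_B-P_B(A_B)\|\le14\,T(B'')V(B),
\]
and $\|\Phi_{B''}\|\le\frac{13}{12}T(B'')/T(B')$ if its level is positive.
\end{lemma}
\begin{proof}
We use induction on the level. At level $0$, both sides of the first inequality vanish. At a positive level, write $T'=T(B')$ and $T''=T(B'')$. The induction hypothesis, Lemma~\ref{lem:alg}(c), and $14\gamma T'\le1/12$ give
\[
\|\Phi_{B''}\|\le\frac{T''}{T'}+14\gamma T''\le\frac{13}{12}\,\frac{T''}{T'}.
\]
Since $A_{B'}=A_B$, we have
\begin{align*}
\Phi_B-P_B(A_B)={}&\Phi_{B''}\bigl(\Phi_{B'}-P_{B'}(A_B)\bigr)+\bigl(\Phi_{B''}-P_{B''}(A_{B''})\bigr)P_{B'}(A_B)\\
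&+\bigl(P_{B''}(A_{B''})-P_{B''}(A_B)\bigr)P_{B'}(A_B).
\end{align*}
Put $V_1:=V(B)-V(B'')$, which bounds both $V(B')$ and $\|A_{B''}-A_B\|$. The head is tame, so $\|P_{B'}(A_B)\|\le1$ and
\[
\|\Phi_{B'}-P_{B'}(A_B)\|\le14\cdot\tfrac67\,T'V_1=12\,T'V_1.
\]
The three terms are therefore at most $13T''V_1$, $14T''V(B'')$, and $T''V_1$, the last by Lemma~\ref{lem:alg}(b). These bounds add up to $14T''V(B)$.
\end{proof}

Next we pass from blocks to arbitrary intervals.

\begin{lemma}\label{lem:interval}
Under Condition~\ref{cond}, the following hold.
\begin{itemize}
\item[(a)] For $0\le i\le k$ and $g\in\R^d$, \ $\|(\Phi_{[0,i)}-p_i(A))g\|\le17\gamma\sum_{j\le J}\tau_j\|Q_j(A)g\|$.
\item[(b)] If $Az=\gamma z$, then $\|(\Phi_\cI-I)z\|\le252\,\gamma\,T(\cI)\|z\|$ for every interval $\cI$.
\end{itemize}
\end{lemma}
\begin{proof}
The quantities $\Phi_\cI$, $p_i$, and $T(\cI)$ are affine in the last step size. A shortened last step is thus a convex combination of the cases in which it is absent or has full size, so we may assume that no step is shortened.

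By Lemmas~\ref{lem:block} and~\ref{lem:alg}, a tame block satisfies
\[
\|\Phi_B\|\le1+14\gamma T(B),\qquad\|\Phi_B-P_B(A)\|\le15\gamma T(B).
\]
Hence any product of the matrices $\Phi_B$ over disjoint tame blocks has norm at most $e^{14\gamma t}\le9/8$.

(a) By Lemma~\ref{lem:alg}(e), the interval $[0,i)$ is a concatenation of tame blocks $B_1,\dots,B_m$, each inside one stage. Telescoping gives
\[
\Phi_{[0,i)}-p_i(A)=\sum_{l=1}^m\Phi_{B_m}\cdots\Phi_{B_{l+1}}\bigl(\Phi_{B_l}-P_{B_l}(A)\bigr)P_{B_{l-1}}(A)\cdots P_{B_1}(A).
\]
If $B_l$ lies in stage $j$, then \eqref{eq:p} bounds the $l$th term, applied to $g$, by $\frac98\cdot15\gamma T(B_l)\|Q_j(A)g\|$. Summing over $l$ proves (a).

(b) Let $\|z\|=1$. Then $\|A_iz\|\le2\gamma$ for all $i$. By Lemmas~\ref{lem:alg}(b) and~\ref{lem:block}, every block satisfies
\begin{equation}\label{eq:whole}
\|(\Phi_B-I)z\|\le T(B)\|A_Bz\|+14\gamma T(B)\le16\gamma T(B).
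\end{equation}
We claim that every proper suffix $\cI$ of a block $B$ satisfies
\begin{equation}\label{eq:suffix}
\|(\Phi_\cI-I)z\|\le224\,\gamma\min\{T(\cI),T(B'')\}.
\end{equation}
This is trivial at level $0$, and it follows by induction if $\cI$ is a proper suffix of $B''$. Otherwise, $\cI$ is a proper suffix $\cI'$ of the tame block $B'$ followed by all of $B''$. Then $\Phi_\cI-I=\Phi_{B''}(\Phi_{\cI'}-I)+(\Phi_{B''}-I)$, and so
\[
\|(\Phi_\cI-I)z\|\le\frac{13\,T(B'')}{12\,T(B')}\cdot224\gamma\cdot\frac67T(B')+16\gamma T(B'')=224\gamma T(B'').
\]
Since $T(\cI)\ge T(B'')$ in this case, \eqref{eq:suffix} follows.

Every nonempty interval is a suffix of a block followed by zero or more tame blocks. For an interval that meets several stages, this follows from Lemma~\ref{lem:alg}(e). Inside one stage, take the smallest block that contains the interval. The interval is either a suffix of that block, or a suffix of its head followed by a proper prefix of its tail. Telescoping over the pieces and using \eqref{eq:whole} and \eqref{eq:suffix} gives (b), because $\frac98\cdot224=252$.
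\end{proof}

\subsection{Effect of negative curvature}\label{sec:neg}
Let $g_0,\dots,g_k$ be any vectors with
\begin{equation}\label{eq:rec}
g_{i+1}=(I-\eta_iH_i)g_i=(I-\eta_iA_i)g_i+\eta_iNg_i.
\end{equation}
Let $\mathcal U$ and $\mathcal W$ be the spectral subspaces of $H$ for the eigenvalues $\lambda\ge2/\tau$ and $\lambda<2/\tau$. Write $g_i=u_i+w_i$ with $u_i\in\mathcal U$ and $w_i\in\mathcal W$. Since $\gamma<2/\tau$, the range of $N$ lies in $\mathcal W$, and $A=H$ on $\mathcal U$. With $H^{-1}$ denoting the inverse on $\mathcal U$, define
\[
E:=\ip{u_0}{H^{-1}u_0},\qquad S_i:=\sum_{l<i}\eta_l\|g_l\|^2,\qquad\Gamma_i:=\sum_{l<i}\eta_l^2\ip{g_l}{Ng_l}.
\]
The next lemma says that the high-curvature part $u_i$ evolves almost as if the Hessian were constant.

\begin{lemma}\label{lem:neg}
Under Condition~\ref{cond} and \eqref{eq:rec}, for all $0\le i\le k$,
\[
\|u_i-p_i(H)u_0\|\le445\,\gamma\sqrt{\tau\bigl(E+\tau\|w_0\|^2+S_i+\Gamma_i\bigr)}.
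\]
\end{lemma}
\begin{proof}
Unrolling \eqref{eq:rec} gives $g_i=\Phi_{[0,i)}g_0+\sum_{n<i}\eta_n\Phi_{(n,i)}Ng_n$. Each vector $z=Ng_n$ lies in $\mathcal W$ and satisfies $Az=\gamma z$. Projecting onto $\mathcal U$ and applying Lemma~\ref{lem:interval}, we obtain
\begin{equation}\label{eq:two}
\|u_i-p_i(H)u_0\|\le17\gamma\sum_{j\le J}\tau_j\|Q_j(A)g_0\|+252\gamma\sum_{n<i}\eta_nt_n\|Ng_n\|,
\end{equation}
where $t_n:=\sum_{n<l<i}\eta_l$. By \eqref{eq:Q},
\[
\sum_{j\le J}\tau_j\|Q_j(A)g_0\|^2\le\tfrac83\bigl(E+\tau\|w_0\|^2\bigr).
\]
By Cauchy--Schwarz, the first term of \eqref{eq:two} is at most $33\gamma\sqrt{\tau(E+\tau\|w_0\|^2)}$.

For the second term, let $v_n$ be the projection of $g_n$ onto the range of $N$. Then $Ng_n=Nv_n$, and \eqref{eq:rec} gives
\[
v_{n+1}=v_n+\eta_n(Nv_n+\omega_n),\qquad\|\omega_n\|\le2\gamma\|g_n\|.
\]
Expanding two quadratic forms and dropping their nonnegative second-order terms yields
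\begin{align*}
\ip{v_{n+1}}{Nv_{n+1}}&\ge\ip{v_n}{Nv_n}+\eta_n\|Nv_n\|^2-\eta_n\|\omega_n\|^2,\\
\|v_{n+1}\|^2&\ge\|v_n\|^2+2\eta_n\ip{v_n}{Nv_n}-4\gamma\eta_n\|g_n\|^2.
\end{align*}
Summing these, we have for $l,m<i$ that
\[
\sum_{n<l}\eta_n\|Nv_n\|^2\le\ip{v_l}{Nv_l}+4\gamma^2S_i,\qquad\sum_{l<m}\eta_l\ip{v_l}{Nv_l}\le\tfrac12\|v_m\|^2+2\gamma S_i.
\]
Since $t_n^2\le2\sum_{n<l\le m<i}\eta_l\eta_m$, it follows that
\begin{align*}
\sum_{n<i}\eta_nt_n^2\|Nv_n\|^2
&\le2\sum_{l\le m<i}\eta_l\eta_m\ip{v_l}{Nv_l}+8\gamma^2t^2S_i\\
&\le2\Gamma_i+(1+4\gamma t+8\gamma^2t^2)S_i\le2(\Gamma_i+S_i).
\end{align*}
By Cauchy--Schwarz and $t\le4\tau/3$, the second term of \eqref{eq:two} is at most $412\gamma\sqrt{\tau(\Gamma_i+S_i)}$. Adding the two bounds completes the proof.
\end{proof}

\subsection{Descent condition}
\begin{proof}[Proof of Proposition~\ref{prop:descent}]
We may discard a final zero step. Let the last step belong to stage $J$. If $J=0$, there is one step, of size at most $1/(2L)$, and \eqref{eq:descent} follows from Assumption~\ref{asm}(a). Assume $J\ge1$ from now on.

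\paragraph{Reduction to a quadratic model}
Let $g_i:=\nabla f(x_i)$, $S:=S_k$, and $\rho:=\sum_{i<k}\|x_{i+1}-x_i\|$. Line~\ref{l:clip} ensures $S\le b_J$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:rho}
\rho^2\le tS\le\tfrac43\tau S,\qquad M\rho\le\frac{1.2c}\tau\le\gamma.
\end{equation}
Set $H:=\nabla^2f(x_0)$ and $H_i:=\int_0^1\nabla^2f(x_i+s(x_{i+1}-x_i))\,ds$. Then \eqref{eq:rec} holds. Moreover, $\|H_i-H\|\le M\rho$ and
\[
\|H_{i+1}-H_i\|\le\tfrac M2\bigl(\|x_{i+1}-x_i\|+\|x_{i+2}-x_{i+1}\|\bigr),
\]
so Condition~\ref{cond} holds.

Put $h_i:=x_i-x_0$ and $q(h):=\ip{g_0}h+\frac12\ip h{Hh}$. The residuals $r_i:=g_i-g_0-Hh_i$ satisfy $\|r_i\|\le\gamma\rho$. By \eqref{eq:trap},
\begin{equation}\label{eq:model}
f(x_k)-f(x_0)\le q(h_k)+\tfrac12\ip{r_k}{h_k}+\tfrac M{12}\rho^3\le q(h_k^{\mathcal U})+q(h_k^{\mathcal W})+\gamma\rho^2,
\end{equation}
where superscripts denote projections. Define
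\begin{gather*}
\Gamma:=\Gamma_k,\qquad S_{\mathcal W}:=\sum_{i<k}\eta_i\|w_i\|^2,\qquad D:=E+S_{\mathcal W}+\Gamma,\\
\Xi:=E+\tau\|w_0\|^2+S+\Gamma,\qquad\delta:=450\gamma\sqrt{\tau\Xi}.
\end{gather*}
By Lemma~\ref{lem:neg} and \eqref{eq:rho}, for all $i\le k$,
\begin{equation}\label{eq:delta}
\|u_i-p_i(H)u_0\|+\gamma\rho\le\delta,\qquad\gamma\rho\le\delta/225,\qquad\tau\delta^2\le10^{-4}\,\Xi.
\end{equation}

\paragraph{Decrease of the model}
Let $\tilde u:=u_0+Hh_k^{\mathcal U}=u_k-r_k^{\mathcal U}$, so that $\|\tilde u-p_k(H)u_0\|\le\delta$. On $\mathcal U$ we have $H^{-1}\preceq(\tau/2)I$, and $|p_k(\lambda)|\le1/2$ by \eqref{eq:Q} and \eqref{eq:p}. Therefore
\[
q(h_k^{\mathcal U})=\tfrac12\ip{\tilde u}{H^{-1}\tilde u}-\tfrac12E\le-\tfrac14E+\tfrac12\tau\delta^2.
\]
On $\mathcal W$ we have $H=A-N$ and $\eta_iA\preceq I$, since $\eta_i\le\tau/2$. Thus
\begin{align*}
q(h_{i+1}^{\mathcal W})-q(h_i^{\mathcal W})&=-\eta_i\ip{w_i-r_i}{w_i}+\tfrac12\eta_i^2\ip{w_i}{Hw_i}\\
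&\le-\tfrac12\eta_i\|w_i\|^2-\tfrac12\eta_i^2\ip{g_i}{Ng_i}+\gamma\rho\,\eta_i\|g_i\|.
\end{align*}
Summing over $i$ and substituting into \eqref{eq:model} gives
\begin{equation}\label{eq:dec}
f(x_k)-f(x_0)\le-\tfrac14D+\tfrac12\tau\delta^2+2\gamma\rho^2.
\end{equation}

\paragraph{Absorbing the errors}
It remains to compare $S$ and $\Xi$ with $D$. By \eqref{eq:delta}, \eqref{eq:p}, and \eqref{eq:Q},
\begin{equation}\label{eq:SU}
S-S_{\mathcal W}=\sum_{i<k}\eta_i\|u_i\|^2\le2\sum_{j\le J}\tau_j\|Q_j(H)u_0\|^2+2t\delta^2\le\tfrac{16}3E+\tfrac83\tau\delta^2.
\end{equation}
To bound $w_0$, consider the stages before $J$. Their total duration $(\tau-\tau_0)/3$ lies in $[\tau/4,\tau/3]$. On $\mathcal W$ we have $I-\eta_iH\succeq(1-2\eta_i/\tau)I\succeq0$, and hence
\[
\|w_{i+1}\|\ge(1-2\eta_i/\tau)\|w_i\|-\gamma\eta_i\|g_i\|.
\]
Consequently $\|w_i\|\ge\|w_0\|/3-\gamma\rho$ throughout these stages, which implies $\|w_0\|^2\le18\|w_i\|^2+18\gamma^2\rho^2$. Averaging over these stages with weights $\eta_i$ and using \eqref{eq:delta}, we obtain
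\[
\tau\|w_0\|^2\le72S_{\mathcal W}+\tau\delta^2.
\]
Together with \eqref{eq:SU}, this gives $\Xi\le73D+4\tau\delta^2$. The last inequality of \eqref{eq:delta} now yields $\Xi\le74D$ and $\tau\delta^2\le D/100$. Then $S\le6D$ by \eqref{eq:SU}, and $\gamma\rho^2\le16cD$ by \eqref{eq:rho}. Finally, \eqref{eq:dec} gives $f(x_k)-f(x_0)\le-D/5\le-S/30$.
\end{proof}

\subsection{Main results}
The complexity bound now follows by counting epochs.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{asm} holds and $0<\eps\le L^2/M$. Algorithm~\ref{alg} reaches an $\eps$-stationary iterate after at most
\[
\frac{90}{c^2}\,\frac{\Delta L^{1/2}M^{1/4}}{\eps^{7/4}}+\frac{3L^{1/2}}{(M\eps)^{1/4}}
\]
steps, each of which uses one gradient evaluation.
\end{theorem}
\begin{proof}
Consider the steps taken before an $\eps$-stationary iterate is reached. If an epoch enters stage $j\ge1$, it has completed stage $j-1$ within budget, so $\tau_{j-1}\eps^2<b_{j-1}$. This implies
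\begin{equation}\label{eq:level}
\tau_j<4\sqrt c\,(M\eps)^{-1/2}\le(M\eps)^{-1/2}.
\end{equation}
The bound $\tau_0\le(M\eps)^{-1/2}$ also holds, because $\eps\le L^2/M$. Thus each epoch has fewer than
\[
2^{j+1}=2\sqrt{\Lambda\tau_j}\le3L^{1/2}(M\eps)^{-1/4}
\]
steps, where $j$ is the last stage that it enters.

An epoch that ends in stage $j$ has $S\ge b_j\ge c^2\eps^{3/2}M^{-1/2}$. By Proposition~\ref{prop:descent}, it decreases $f$ by at least $S/30$. Hence at most $30c^{-2}\Delta M^{1/2}\eps^{-3/2}$ epochs end. Adding one unfinished epoch and multiplying by the bound on the length proves the claim.
\end{proof}

The first term dominates when $\eps\le M^{1/3}\Delta^{2/3}$. Theorem~\ref{thm:main} therefore matches \eqref{eq:zhou} up to a universal constant in the whole range where that lower bound is stated.

As in \cite{MT}, the descent condition can also serve as a test for unknown constants. Run Algorithm~\ref{alg} with arbitrary guesses $L_0,M_0>0$, and check \eqref{eq:descent} at the end of each epoch. If it fails, return to the first point of that epoch and double both guesses.

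\begin{corollary}\label{cor:free}
Suppose that Assumption~\ref{asm} holds and $0<\eps\le L_0^2/M_0$. Let $m\ge0$ be the smallest integer such that $\bar L:=2^mL_0\ge L$ and $\bar M:=2^mM_0\ge M$. The variant above reaches an $\eps$-stationary point after at most
\[
90c^{-2}\Delta\bar L^{1/2}\bar M^{1/4}\eps^{-7/4}+3(m+1)\bar L^{1/2}(\bar M\eps)^{-1/4}
\]
steps.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:descent}, the test fails at most $m$ times. The derivation of \eqref{eq:level} and of the epoch length does not require the guesses to be correct. An accepted epoch therefore takes at most $90c^{-2}\bar L^{1/2}\bar M^{1/4}\eps^{-7/4}$ steps per unit decrease of $f$. Each rejected or unfinished epoch takes at most $3\bar L^{1/2}(\bar M\eps)^{-1/4}$ steps.
\end{proof}

The next theorem shows that the feedback in Algorithm~\ref{alg} cannot be replaced by a better fixed schedule. Its proof is in Appendix~\ref{app:lower}.

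\begin{theorem}\label{thm:lower}
Let $\Delta\ge26L^3/M^2$, $0<\eps\le L^2/(40M)$, and $K\le L\Delta/(160\eps^2)$. For any $\eta_0,\dots,\eta_{K-1}>0$, there is a function $f:\R\to\R$ satisfying Assumption~\ref{asm} and $f(0)-\inf f\le\Delta$ such that the iterates \eqref{eq:gd} from $x_0=0$ have $|f'(x_k)|>\eps$ for all $0\le k\le K$.
\end{theorem}

Finally, we consider saddle points. The \emph{perturbed variant} has two parameters $J$ and $R$. At the start of each epoch, it adds to $x$ a vector drawn uniformly from the ball of radius $R$. It stops when an epoch completes stage $J$ without restarting, and it returns the iterate of that epoch with the smallest gradient norm.

\begin{theorem}\label{thm:second}
Suppose that Assumption~\ref{asm} holds, $\Delta>0$, $0<\eps\le L^2/M$, and $0<\zeta<1$. Let
\[
\chi:=C\log\Bigl(2+\frac d\zeta\Bigl(\frac{L\Delta}{\eps^2}+\frac{L^2}{M\eps}\Bigr)\Bigr)
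\]
for a sufficiently large universal constant $C$. With $J$ and $R$ as in Appendix~\ref{app:second}, the perturbed variant stops after
\[
O\bigl(\chi^7\Delta L^{1/2}M^{1/4}\eps^{-7/4}+\chi L^{1/2}(M\eps)^{-1/4}\bigr)
\]
steps. With probability at least $1-\zeta$, its output satisfies $\|\nabla f(x)\|\le\eps$ and $\nabla^2f(x)\succeq-2\sqrt{M\eps}\,I$.
\end{theorem}

\subsection{Discussion}
We close with three comments on the analysis and its scope.

\paragraph{Order of the steps}
An error made in the head of a block is amplified by up to $T(B'')/T(B')$, which is unbounded. But the head is short, and its error is proportional to $T(B')$, so the two effects cancel. This is the mechanism of Lemma~\ref{lem:pair}. The factor $6/7$ in Lemma~\ref{lem:alg}(d) then makes the contributions of the different levels summable, which is why no logarithm appears.

\paragraph{Negative curvature}
Splitting a quadratic model along the spectrum of a fixed Hessian is standard \cite{JNJ,LL}. Long steps add a difficulty: a gradient that grows along negative curvature leaks into directions of high curvature, where it is amplified again. Lemma~\ref{lem:neg} bounds this leak in terms of $S$ and $\Gamma$, and both are absorbed by the decrease in \eqref{eq:dec}.

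\paragraph{Limitations}
The value $c=10^{-5}$ is chosen for ease of proof. The resulting constants are large, and we make no claim about practical performance. The variant in Corollary~\ref{cor:free} discards up to $m$ epochs, and its bound is optimal only when $\bar L=O(L)$ and $\bar M=O(M)$. We do not know whether step sizes alone can reach the $\tilde O(\eps^{-5/3})$ bound available under Lipschitz third derivatives \cite{CDHS17}.

\appendix
\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
The rescaling $f(x)=(L^3/M^2)\tilde f(Mx/L)$ reduces the claim to $L=M=1$. We construct $\varphi:=-f'$ from constant pieces and \emph{ramps}. A ramp from $a$ to $b$, where $|a-b|\le2$, is the function $a+(b-a)(1-\cos(\pi s/4))/2$ on $s\in[0,4]$. Any continuous function built from such pieces has $|\varphi'|\le1$ and a $1$-Lipschitz derivative, so $f$ satisfies Assumption~\ref{asm}.

Call a step \emph{long} if it is at least $20$, and group the other steps into maximal \emph{runs}. Set $\varphi=1$ on $(-\infty,0]$. We extend $\varphi$ from left to right so that every long step and every run begins and ends at a point where $\varphi=1$ and $\varphi'=0$.

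\paragraph{Long steps}
A long step $\eta$ from $x$ lands at $x+\eta$. On $[x,x+\eta]$, let $\varphi$ ramp to $-1$, stay there, and ramp back to $1$. The integral of $\varphi$ over this interval is $8-\eta\le-12$, and its integral over any initial part is at most $4$.

\paragraph{Runs}
Consider a run of $n$ steps from $x$, with duration $T\le20n$. If $T\le8$, set $\varphi=1$ on $[x,x+T]$. Otherwise, for $s\ge0$, let $\varphi_s$ start at $x$, ramp down to $\max\{1-s,2\eps\}$, stay there for a length $m(s):=\max\{s-1,0\}$, ramp up to $1$, and then remain constant.

The final position $X(s)$ of the run is continuous in $s$. It satisfies $X(0)=x+T>x+8$, and $X(s)\le x+T$ for all $s$. Hence $X(s)=x+8+m(s)$ for some $s$, and we take $\varphi=\varphi_s$ on $[x,X(s)]$. All iterates of the run lie in this interval, where $\varphi\ge2\eps$.

If $m(s)>0$, the flat part has height $2\eps$. The step that enters it has length less than $20$, and a step $\eta$ that starts on it has length $2\eps\eta$. Thus $m(s)\le20+2\eps T$. In every case, the integral of $\varphi$ over the run is at most
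\[
8+2\eps(20+2\eps T)\le9+80\eps^2n.
\]

\paragraph{Total decrease}
After $x_K$, let $\varphi$ ramp to $0$ and stay there. Every run except the last is followed by a long step, which cancels its constant $9$. Therefore
\[
f(0)-\inf f=\sup_x\int_0^x\varphi\le13+80\eps^2K\le\Delta.
\]
All iterates satisfy $|f'(x_k)|\ge2\eps$, which completes the proof.\qed

\section{Proof of Theorem~\ref{thm:second}}\label{app:second}
Let $J\ge1$ be the smallest integer with $\tau:=\tau_J\ge\chi^2/\sqrt{M\eps}$, so that $\tau<4\chi^2/\sqrt{M\eps}$. Put $b:=b_J$, $\gamma:=2c/\tau$, and
\[
R:=\min\Bigl\{\frac c{2M\tau},\ \frac b{120\sqrt{2L\Delta}},\ \sqrt{\frac b{60L}}\Bigr\}.
\]

\paragraph{Number of steps}
At a point with $f(x)\le f(x_{\rm init})$, we have $\|\nabla f(x)\|\le\sqrt{2L\Delta}$, so the perturbation raises $f$ by at most $b/60$. An epoch that restarts then lowers $f$ by at least $b/30$. Hence there are at most $n_{\rm ep}:=1+60\Delta/b$ epochs, each with at most $2\sqrt{\Lambda\tau}$ steps. This gives the stated count. In the last epoch $S<b$, so the output satisfies $\|\nabla f(x)\|^2\le b/\tau\le\eps^2$.

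\paragraph{Escape from saddle points}
We use the coupling argument of Jin et al.\ \cite{JGNKJ}. Let $H$ be the Hessian at the unperturbed first point of an epoch. Suppose that its smallest eigenvalue is $-\mu\le-\sqrt{M\eps}$, with unit eigenvector $v$. Consider two perturbations that differ by a multiple of $v$, and suppose that both resulting trajectories $(x_i)$ and $(x_i')$ complete stage $J$ without restarting, in $k$ steps.

By \eqref{eq:rho} and the choice of $R$, both trajectories stay within distance $\gamma/M$ of the unperturbed point. Their difference $e_i:=x_i'-x_i$ satisfies $e_{i+1}=(I-\eta_iH_i)e_i$, where
\[
H_i:=\int_0^1\nabla^2f(x_i+se_i)\,ds.
\]
The total variation of these matrices is at most $M$ times the average of the two path lengths. Hence Condition~\ref{cond} holds.

Put $\pi_i:=p_i(-\mu)$, which is increasing in $i$, and $\xi:=\|e_0\|$. We prove by induction that
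\begin{equation}\label{eq:grow}
\|e_i-\pi_ie_0\|\le\pi_i\xi/2.
\end{equation}
Assume this for all earlier indices, so that $\|e_l\|\le2\pi_l\xi$ for $l<i$. Apply Lemma~\ref{lem:neg} to the sequence $(e_l)$. Here $u_0=0$ and $S_i\le\frac{16}3\tau\pi_i^2\xi^2$. Since $\|N\|\le2\mu$, $\eta_l\le\tau/2$, and $2\eta_l\mu\pi_l^2\le\pi_{l+1}^2-\pi_l^2$, we also have $\Gamma_i\le2\tau\pi_i^2\xi^2$. The lemma therefore gives
\[
\|e_i^{\mathcal U}\|\le445\cdot3\gamma\tau\,\pi_i\xi.
\]
On $\mathcal W$ we have $\|I-\eta_lH\|\le1+\eta_l\mu$. Unrolling the recursion there gives
\[
\|e_i^{\mathcal W}-\pi_ie_0\|\le\gamma\sum_{l<i}\eta_l\frac{\pi_i}{\pi_{l+1}}\|e_l\|\le3\gamma\tau\,\pi_i\xi.
\]
As $\gamma\tau=2c$, these two bounds prove \eqref{eq:grow}.

Write $\mu/\Lambda=\sinh^2\phi$. Since $\mu\le\Lambda/2$, we have $\phi\ge\frac12\sqrt{\mu/\Lambda}$. The recursion for $\ell_j$ gives $\ell_j(-\mu)=-\sinh^2(2^j\phi)$, and thus
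\[
\pi_k\ge1-\ell_J(-\mu)=\cosh^2(2^J\phi)\ge\tfrac14e^{\sqrt{\tau\mu}}\ge\tfrac14e^\chi.
\]
Combining this with \eqref{eq:grow} and $\|e_k\|\le2\gamma/M$ yields $\xi\le16\gamma e^{-\chi}/M$.

The perturbations for which the epoch completes stage $J$ therefore meet each line parallel to $v$ in a set of diameter at most $16\gamma e^{-\chi}/M$. The ratio of the volumes of the balls of radius $R$ in dimensions $d-1$ and $d$ is at most $\sqrt d/R$. By a union bound, the probability that the method stops in an epoch with $\mu\ge\sqrt{M\eps}$ is at most
\[
16\,n_{\rm ep}\sqrt d\,e^{-\chi}\frac\gamma{MR}.
\]
With $Y:=L\Delta/\eps^2+L^2/(M\eps)\ge1$, we have $n_{\rm ep}=O(\chi^6Y)$ and $\gamma/(MR)=O(\chi^4\sqrt Y)$. The probability is thus at most $\zeta$ when $C$ is large enough. Outside this event, the Hessian at the output is at least $-(\sqrt{M\eps}+\gamma)I\succeq-2\sqrt{M\eps}\,I$.\qed

\end{document}
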